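\documentclass[12pt,a4paper,notitlepage]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsfonts,amssymb,mathtools}
\usepackage{cite}
\usepackage{indentfirst}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dfn}[1]{\textit{\textbf{#1}}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\rank}{rank}

\title{Non-shellability of complete simplicial fans.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The boundary of a simplicial polytope is shellable, and it is also the underlying sphere of a complete fan. It is a long-standing question whether the second property alone implies the first. We show that it does not. In every dimension $d\geq 4$ we construct complete fans which are flag and unimodular, like the fans of finite type cluster algebras, but which are not shellable, or even constructible. The bound on $d$ is optimal. The obstruction is a rank inequality for linking numbers, which holds in every constructible $3$-sphere and fails for a certain straight-line graph. We also obtain a non-constructible linear triangulation of the tetrahedron, and smooth complete toric varieties with no torus-invariant affine paving.
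\end{abstract}

\tableofcontents

\section{Introduction}

Cluster theory produces many simplicial spheres, and for each of them one would like to know how close it comes to being a convex polytope. For a cluster complex of finite type this was settled in two steps. Fomin and Zelevinsky \cite{FZ} used the root system to realise the complex as a complete unimodular fan. With Chapoton \cite{CFZ} they then showed that this fan comes from a polytope. Shellability follows, by the theorem of Bruggesser and Mani \cite{BM}.

For the quasi-arc complex of the M\"obius strip, defined by Dupont and Palesi \cite{DP}, no root system was available. Wilson \cite{Wil} instead built a shelling by hand, and deduced from a theorem of Danaraj and Klee \cite{DK} that the complex is a PL-sphere. For multiassociahedra, fans have been constructed in cases where no polytope was found \cite{BCL,CRS}. So there are two standard substitutes for a polytope, namely a shelling and a complete fan, and it is natural to ask whether the geometric one yields the combinatorial one.

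\begin{center}
\textit{Is every complete simplicial fan shellable?}
\end{center}

The question is much older than cluster algebras, and can also be phrased for star-shaped spheres or for geodesic triangulations of the round sphere. Kleinschmidt and Smilansky \cite{KS} proved that complete simplicial fans are partitionable, which is a weak form of shellability. Kleinschmidt and Onn \cite{KO} recorded the belief that fans and shellable complexes form incomparable classes. See \cite[Lecture 8]{Zie} for background.

As far as we know, no counterexample has been found before. Rudin \cite{Rud} gave a linear triangulation of the tetrahedron that is not shellable, but this is a ball, and its boundary restricts the possible shellings. Non-shellable spheres were found by Lickorish \cite{Lic}, and non-constructible ones by Hachimori and Ziegler \cite{HZ}; see also \cite{EH}. These examples contain a knot with very few edges, typically three, whereas a geodesic triangle is never knotted. In the positive direction, Adiprasito and Benedetti \cite{AB} showed that a linear triangulation of a convex polytope becomes shellable after two barycentric subdivisions, and after one in dimension three.

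We answer the question in the negative. Recall that constructibility is a weaker property than shellability. \newline

\noindent \textbf{Main Theorem.} (Theorem \ref{Main}). \textit{For $d\geq 4$, every complete rational fan in $\R^d$ has a flag unimodular refinement which is not constructible, and so not shellable.} \newline

Triangulated spheres of dimension at most two are shellable, so $d\geq 4$ cannot be improved. Cluster fans of finite type are flag and unimodular, and the theorem shows that these properties do not account for their shellability. We draw two consequences. \newline

\noindent \textbf{Corollary.} (Corollary \ref{tetrahedron}). \textit{The tetrahedron has a linear triangulation which is not constructible.} \newline

\noindent \textbf{Corollary.} (Corollary \ref{toric}). \textit{In every dimension $d\geq 4$ there is a smooth complete toric variety with no torus-invariant affine paving.} \newline

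The idea of obstructing a shelling by the way a subgraph is embedded comes from \cite{Lic,HZ,EH}. In place of one complicated knot we use the linking numbers between two dense graphs. A partial shelling of a $3$-sphere is a ball, and a cycle inside a ball cannot link a cycle outside it. Hence the matrix recording how the inside edges of one graph cross the outside edges of the other has rank at most the number of \emph{vertices}. This is a bound on a cut-rank, in the spirit of Oum and Seymour \cite{OS}. For straight-line graphs such ranks can be much larger, and we arrange that this happens at some stage of every possible shelling.

Section \ref{fans} contains the facts about fans that we need. In Section \ref{shellability} we recall shellability and constructibility, and prove the rank inequality. The graph is built in Section \ref{main section}, which ends with the proofs of the results above.

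\section{Simplicial fans}
\label{fans}

We follow the conventions of \cite{CLS}. A \dfn{cone} is a strongly convex rational polyhedral cone in $\R^d$.

\begin{defn}
A \dfn{fan} is a finite collection of cones, closed under taking faces, in which any two cones meet in a common face. It is \dfn{complete} if its cones cover $\R^d$. A \dfn{refinement} of a fan is a fan with the same union, each of whose cones lies in a cone of the original.
\end{defn}

\begin{defn}
A cone is \dfn{simplicial} if it is generated by linearly independent vectors, and \dfn{unimodular} if it is generated by part of a basis of $\Z^d$. A fan is simplicial, or unimodular, if all of its cones are.
\end{defn}

A simplicial fan $\Sigma$ determines a simplicial complex $\Delta(\Sigma)$, whose vertices are the rays of $\Sigma$ and whose faces are its cones. We call $\Sigma$ \dfn{flag} if every set of pairwise adjacent vertices of $\Delta(\Sigma)$ is a face. If $\Sigma$ is complete then intersecting with the unit sphere identifies $\Delta(\Sigma)$ with a triangulation of $S^{d-1}$.

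Let $\tau$ be a cone of a complete simplicial fan $\Sigma$. The cones containing $\tau$ project to a complete simplicial fan $\Sigma/\tau$ in $\R^d/\operatorname{span}(\tau)$, and $\Delta(\Sigma/\tau)$ is the link of $\tau$ in $\Delta(\Sigma)$.

We use two standard theorems. In both it is essential for us that the given cones are not subdivided.

\begin{thm}[Sumihiro \cite{Sum}; see \cite{EI} for a combinatorial proof]
\label{completion}
Every fan is a subfan of a complete fan.
\end{thm}

\begin{thm}[\cite{CLS}, Theorem 11.1.9]
\label{resolution}
Every fan $\mathcal F$ has a unimodular refinement which contains every unimodular cone of $\mathcal F$.
\end{thm}

\begin{prop}
\label{extension}
Let $\mathcal F$ be a complete fan. Let $\mathcal K$ be a flag unimodular fan whose cones all lie in a single cone $\sigma$ of $\mathcal F$. Then $\mathcal K$ is a subfan of some flag unimodular refinement of $\mathcal F$.
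\end{prop}

\begin{proof}
Extend $\mathcal K$ to a complete fan by Theorem \ref{completion}, and intersect its cones with those of $\mathcal F$. This gives a refinement of $\mathcal F$, which contains each $\kappa\in\mathcal K$ because $\kappa=\kappa\cap\sigma$. By Theorem \ref{resolution} there is a unimodular refinement $\Sigma_0$ of $\mathcal F$ containing $\mathcal K$.

Let $\mathcal K'$ consist of $\mathcal K$ and all the rays of $\Sigma_0$; this fan is still flag. For $\tau\in\Sigma_0\setminus\mathcal K'$ let $b_\tau$ be the sum of the primitive generators of $\tau$. Perform the star subdivisions at all the $b_\tau$, in order of decreasing $\dim\tau$. Each step preserves unimodularity and leaves the cones of $\mathcal K'$ untouched. The resulting complex is the barycentric subdivision of $\Delta(\Sigma_0)$ relative to $\Delta(\mathcal K')$. Its faces are the sets
\[
\rho\cup\{b_{\tau_1},\ldots,b_{\tau_r}\},\qquad r\geq 0,
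\]
where $\rho\in\mathcal K'$, $\tau_i\in\Sigma_0\setminus\mathcal K'$ and $\rho\subset\tau_1\subsetneq\cdots\subsetneq\tau_r$. Since $\mathcal K'$ is flag, a set of vertices has this form as soon as each pair of them does. So the subdivision is flag.
\end{proof}

\section{Shellability}
\label{shellability}

This section shows that a constructible $3$-sphere contains balls of every approximate size, and that any ball restricts the linking numbers of the graphs in the sphere.

\subsection{Shellable and constructible complexes.}

\begin{defn}
A pure $m$-dimensional simplicial complex is \dfn{shellable} if its facets can be ordered $F_1,F_2,\ldots$ so that, for each $i\geq 2$, the faces of $F_i$ lying in an earlier facet form a pure $(m-1)$-dimensional complex.
\end{defn}

\begin{defn}
A pure $m$-dimensional simplicial complex $C$ is \dfn{constructible} if it is a simplex, or if $C=C_1\cup C_2$, where $C_1$ and $C_2$ are constructible of dimension $m$ and $C_1\cap C_2$ is constructible of dimension $m-1$.
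\end{defn}

We call a simplicial fan $\Sigma$ shellable, or constructible, if $\Delta(\Sigma)$ is. The following facts are well known. The third is due to Zeeman, and extends the theorem of Danaraj and Klee.

\begin{prop}[see \cite{bjorner}, Section 11, and \cite{HZ}]
\label{facts}
\mbox{}
\begin{enumerate}
\item[(i)] A shellable complex is constructible.
\item[(ii)] The link of any face in a constructible complex is constructible.
\item[(iii)] A constructible complex in which each face of codimension one lies in at most two facets is a PL-ball or a PL-sphere.
\end{enumerate}
\end{prop}

By a \dfn{ball} in a triangulated $3$-sphere we mean a subcomplex homeomorphic to the closed $3$-ball. By (iii), every proper constructible $3$-dimensional subcomplex is a ball.

\begin{lem}
\label{balanced}
Let $\Delta$ be a triangulated $3$-sphere and let $E$ be a set of $m\geq 9$ of its edges. Suppose $E$ is contained in a constructible $3$-dimensional subcomplex. Then some ball in $\Delta$ contains more than $m/3$, and at most $2m/3$, of the edges in $E$.
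\end{lem}

\begin{proof}
Among the constructible $3$-dimensional subcomplexes containing more than $2m/3$ edges of $E$, let $C$ be minimal under inclusion. A tetrahedron has only $6\leq 2m/3$ edges, so $C=C_1\cup C_2$ as in the definition. Both $C_i$ are proper subcomplexes of $C$, since their intersection is $2$-dimensional. Hence both are balls, and by minimality each contains at most $2m/3$ edges of $E$. One of them contains more than $m/3$.
\end{proof}

\subsection{Linking numbers across a ball.}

Let $H$ be a graph with oriented edges. A \dfn{cycle} of $H$ is a vector in the kernel of the boundary map $\R^{E(H)}\to\R^{V(H)}$.

Suppose two graphs $H$ and $H'$ are mapped to $S^3$, or to $\R^3$, with disjoint images. A cycle $z$ of $H$ and a cycle $w$ of $H'$ then have a \dfn{linking number} $\lk(z,w)$, the intersection number of $z$ with a $2$-chain bounded by $w$. It is bilinear and symmetric. It is unchanged by homotopies during which the two cycles stay disjoint.

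\begin{defn}
A real matrix $M$, with rows indexed by $E(H)$ and columns by $E(H')$, is a \dfn{linking matrix} for $(H,H')$ if there is a constant $c\neq0$ such that
\[
\lk(z,w)=c\,z^{T}Mw
\]
for all cycles $z$ of $H$ and $w$ of $H'$. We write $M[Y,Y']$ for its submatrix with rows $Y$ and columns $Y'$.
\end{defn}

\begin{prop}
\label{rank}
Let $H$ and $H'$ be non-empty vertex-disjoint graphs in the $1$-skeleton of a triangulated $3$-sphere, with linking matrix $M$. Let $B$ be a ball, and let $Y\subseteq E(H)$ and $Y'\subseteq E(H')$. Suppose that one of $Y,Y'$ consists of edges of $B$, and the other contains no edge of $B$. Then
\[
\rank M[Y,Y']\leq |V(H)|+|V(H')|-2 .
\]
\end{prop}

\begin{proof}
By symmetry we may assume that $Y$ lies in $B$. Let $z$ be a cycle supported on $Y$ and $w$ a cycle supported on $Y'$.

The interior $B^\circ$ of the ball is an open subset of the sphere. An edge which is not in $B$ has its relative interior disjoint from $B$, so even the closed edge is disjoint from $B^\circ$. Thus the support of $w$ avoids $B^\circ$. Now identify $B$ with the unit ball and contract $z$ radially to the centre. At the start $z$ lies in $H$, and at all later times it lies in $B^\circ$. It therefore never meets $w$, and so $z^TMw=0$.

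The cycles supported on $Y$ form a subspace $Z\subseteq\R^Y$. Its codimension is at most $|V(H)|-1$, since every boundary has coordinate sum zero. Likewise the cycles supported on $Y'$ form a subspace $Z'\subseteq\R^{Y'}$ of codimension at most $|V(H')|-1$. We have shown that $M[Y,Y']$ maps $Z'$ into $Z^\perp$. So its rank is at most $\dim Z^\perp+\operatorname{codim}Z'$, which gives the bound.
\end{proof}

\section{Main Theorem}
\label{main section}

We shall construct a straight-line graph $G$ with five components $H_0,\ldots,H_4$. The edges of $H_0$ are indexed by the points of a four-dimensional grid. Given a ball, Proposition \ref{rank} applied to $(H_0,H_k)$ will show that neighbours in the $k$-th direction of the grid rarely lie on different sides of it. Taken together, the four directions force the ball to contain either very few or nearly all of the edges of $H_0$. This is incompatible with Lemma \ref{balanced}.

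\subsection{Reducing the problem to dimension four.}

\begin{defn}
Let $\mathcal G$ be a flag unimodular fan whose cones lie in the non-negative orthant of $\R^4$. Call $\mathcal G$ \dfn{obstructing} if, for every complete simplicial fan $\Sigma$ in $\R^4$ having $\mathcal G$ as a subfan, no constructible $3$-dimensional subcomplex of $\Delta(\Sigma)$ contains $\Delta(\mathcal G)$.
\end{defn}

\begin{lem}
\label{reduction}
Suppose an obstructing fan exists. Let $\mathcal F$ be a complete fan in $\R^d$, where $d\geq4$, and let $\sigma$ be a maximal cone of $\mathcal F$. Then $\mathcal F$ has a flag unimodular refinement $\Sigma$ such that neither $\Sigma$, nor the subfan of $\Sigma$ subdividing $\sigma$, is constructible.
\end{lem}

\begin{proof}
By Theorem \ref{resolution} there is a unimodular $d$-dimensional cone inside $\sigma$. Taking its generators as the basis of $\Z^d$, we may assume that $\sigma$ contains the non-negative orthant.

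Place an obstructing fan $\mathcal G$ in the span of the first four basis vectors. Let $\tau$ be the cone generated by the other $d-4$, so that $\tau=\{0\}$ when $d=4$. Let $\mathcal K$ consist of the sums of a cone of $\mathcal G$ and a face of $\tau$. This is a flag unimodular fan inside $\sigma$. By Proposition \ref{extension} it is a subfan of a flag unimodular refinement $\Sigma$ of $\mathcal F$.

Let $C$ be the complex of either of the two fans in the statement. It is pure of dimension $d-1$ and contains $\Delta(\mathcal K)$. The quotient $\Sigma/\tau$ is a complete simplicial fan in $\R^4$ having $\mathcal G$ as a subfan. The link of $\tau$ in $C$ is a $3$-dimensional subcomplex of $\Delta(\Sigma/\tau)$ containing $\Delta(\mathcal G)$, so it is not constructible. By Proposition \ref{facts}(ii), neither is $C$.
\end{proof}

\subsection{Construction of the graph.}

\noindent \textbf{\underline{Notation}:}

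\begin{itemize}
\item Fix an integer $n\geq2$ and put $X:=\{0,1,\ldots,n-1\}^4$. Let $u_1,\ldots,u_4$ be the standard basis of $\R^4$. A \dfn{step in direction $k$} is a pair $\{x,x+u_k\}$ of points of $X$.

\item For $x\in X$ put $x':=(x_1,x_2,0,0)$ and $x'':=(0,0,x_3,x_4)$, so that $x=x'+x''$.

\item Let $H$ be the complete bipartite graph with $n^2$ left vertices and $n^2$ right vertices, each set being indexed by $\{0,\ldots,n-1\}^2$. Its edges are indexed by $X$: the edge $x$ is oriented from the left vertex $(x_1,x_2)$ to the right vertex $(x_3,x_4)$.

\item Let $G$ be the disjoint union of five copies $H_0,\ldots,H_4$ of $H$. Write $e_x$ for the edges of $H_0$, and $f^k_x$ for the edges of $H_k$, where $k\in\{1,2,3,4\}$.

\item Fix real numbers $\theta_1,\ldots,\theta_4$ which are linearly independent over $\Q$. For $\eps>0$ define linear functions on $\R^4$ by
\[
a(x):=\sum_{l=1}^4x_l,\qquad b(x):=\sum_{l=1}^4\theta_lx_l,\qquad s_k(x):=b(x)-(\theta_k-\eps)a(x),
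\]
and put $P(x):=(a(x),b(x))\in\R^2$.
\end{itemize}

The map $P$ projects the grid to the plane. The function $s_k$ views this projection from a direction very close to that of $P(u_k)$, so that the two ends of a step in direction $k$ appear next to each other.

\begin{lem}
\label{order}
If $\eps$ is small enough then, for every $k$ and all distinct $x,y\in X$,
\[
s_k(x+u_k)=s_k(x)+\eps\qquad\text{and}\qquad |s_k(x)-s_k(y)|\geq\eps .
\]
\end{lem}

\begin{proof}
The equality is immediate. For the inequality, write
\[
s_k(x)-s_k(y)=\sum_{l\neq k}(\theta_l-\theta_k)(x_l-y_l)+\eps\,\big(a(x)-a(y)\big).
\]
If $x$ and $y$ differ only in the $k$-th coordinate, this is a non-zero integer multiple of $\eps$. Otherwise the sum over $l\neq k$ is non-zero, by the choice of the $\theta_l$. That sum does not depend on $\eps$, and $X$ is finite, so the inequality holds for small $\eps$.
\end{proof}

Fix such an $\eps$. For $k\in\{1,2,3,4\}$ define a matrix $M_k$, with rows and columns indexed by $X$, by
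\[
M_k(x,y):=\begin{cases}\phantom{-}1&\text{if } s_k(x)\leq s_k(y),\\ -1&\text{if } s_k(x)>s_k(y).\end{cases}
\]

A \dfn{placement} of $G$ is a map from $G$ to $\R^3$ which is affine on each edge. It need not be injective. Call a placement \dfn{woven} if, for every $k\in\{1,2,3,4\}$, the images of $H_0$ and $H_k$ are disjoint and $M_k$ is a linking matrix for $(H_0,H_k)$.

\begin{lem}
\label{woven}
$G$ has a woven placement.
\end{lem}

\begin{proof}
Let $\Pi$ be the plane $\R^2\times\{0\}$, which we identify with $\R^2$. Place $H_0$ so that $e_x$ runs from $(2P(x'),-1)$ to $(2P(x''),1)$. This edge crosses $\Pi$ once, upwards, at the point $P(x')+P(x'')=P(x)$.

Fix $k$. We place $H_k$ inside $\Pi$. Replace the standard coordinates $(\alpha,\beta)$ of $\Pi$ by $(\alpha,\eta)$, where $\eta=\beta-(\theta_k-\eps)\alpha$. In the new coordinates $P(x)=(a(x),s_k(x))$. For a large number $L>4n$, let $f^k_y$ run
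\[
\text{from}\quad\big(-L,\ 2s_k(y')+\tfrac{\eps}{2}\big)\quad\text{to}\quad\big(L,\ 2s_k(y'')+\tfrac{\eps}{2}\big).
\]
The first point depends only on $(y_1,y_2)$ and the second only on $(y_3,y_4)$, so this does define a map on $H_k$. Along $f^k_y$ we have
\[
\eta=s_k(y)+\frac{\eps}{2}+\frac{\alpha}{L}\big(s_k(y'')-s_k(y')\big).
\]
Choose $L$ so large that the last term has absolute value less than $\eps/2$ whenever $0\leq\alpha\leq4n$ and $y\in X$. Then $f^k_y$ crosses the line $\alpha=a(x)$ at a point with
\[
s_k(y)<\eta<s_k(y)+\eps .
\]
By Lemma \ref{order}, this point is above $P(x)$ if $M_k(x,y)=1$, and below $P(x)$ if $M_k(x,y)=-1$. In particular $H_k$ avoids all the points $P(x)$, and so is disjoint from $H_0$.

Let $w$ be a cycle of $H_k$. Its winding number about $P(x)$ can be found by counting signed crossings with either of the two vertical rays starting at $P(x)$. Every edge of $H_k$ is oriented from left to right, so
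\[
\operatorname{wind}(w,P(x))=\sum_{y:\,M_k(x,y)=-1}w_y=-\sum_{y:\,M_k(x,y)=1}w_y .
\]
Averaging the two expressions gives $-\frac12\sum_yM_k(x,y)w_y$.

The cycle $w$ bounds a $2$-chain in $\Pi$ whose multiplicity at each point is the winding number. Hence, for every cycle $z$ of $H_0$,
\[
\lk(z,w)=\pm\sum_{x\in X}z_x\operatorname{wind}(w,P(x))=\mp\tfrac12\,z^TM_kw ,
\]
where the sign depends only on the orientation convention.
\end{proof}

This placement is far from injective, but a small perturbation corrects that.

\begin{lem}
\label{lattice}
$G$ has an injective woven placement $v\mapsto q_v$ such that every $q_v$ has positive integer coordinates, and $q_v-q_{\tilde v}$ is a primitive vector for every edge $v\tilde v$ of $G$.
\end{lem}

\begin{proof}
Linking numbers are homotopy invariant, so being woven is an open condition on the positions of the vertices. It is also preserved by invertible affine maps. We may therefore perturb the placement of Lemma \ref{woven} so that the vertices are rational, have distinct first coordinates, and no four of them are coplanar. The last condition is open, and makes the placement injective. After scaling and translating, the vertices are points $p_v=(p_{v,1},p_{v,2},p_{v,3})$ with positive integer coordinates.

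Let $D$ be the product of the numbers $|p_{v,1}-p_{\tilde v,1}|$ over all edges $v\tilde v$. Put $c_v=0$ for left vertices and $c_v=1$ for right vertices. For a positive integer $t$ define
\[
q_v:=(p_{v,1},\ tD\,p_{v,2}+c_v,\ p_{v,3}).
\]
If we divide the second coordinates by $tD$, these points converge to the $p_v$ as $t\to\infty$. So for large $t$ they give an injective woven placement. For an edge $v\tilde v$, the first coordinate of $q_v-q_{\tilde v}$ divides $D$, and the second is congruent to $\pm1$ modulo $D$. These two coordinates are therefore coprime.
\end{proof}

\begin{defn}
\label{Gn}
Let $\mathcal G_n$ be the fan in $\R^4$ which consists of the origin, the rays through the vectors $(q_v,1)$, and the cones generated by $(q_v,1)$ and $(q_{\tilde v},1)$ for the edges $v\tilde v$ of $G$.
\end{defn}

This is a fan because the placement is injective, and it lies in the non-negative orthant. It is unimodular because each $q_v-q_{\tilde v}$ is primitive. We have $\Delta(\mathcal G_n)=G$, which is flag since $G$ has no triangles.

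\subsection{Balls cannot divide the graph evenly.}

\begin{prop}
\label{uneven}
Let $\Sigma$ be a complete simplicial fan in $\R^4$ having $\mathcal G_n$ as a subfan. If a ball in $\Delta(\Sigma)$ contains exactly $\mu n^4$ of the $n^4$ edges of $H_0$, then
\[
\mu(1-\mu)<\frac{16}{n}.
\]
\end{prop}

\begin{proof}
Radial projection maps $\R^3\times\{1\}$ homeomorphically onto an open hemisphere, and carries our placement of $G$ to the subcomplex $\Delta(\mathcal G_n)$. So $M_k$ is a linking matrix for $(H_0,H_k)$ in the sphere $\Delta(\Sigma)$.

Colour an edge of $G$ red if it lies in the ball, and blue otherwise. Give each point $x\in X$ the colour of $e_x$, and call a step \dfn{mixed} if its two ends have different colours. We estimate the number of mixed steps in two ways.

\begin{claim}
\label{upper}
There are fewer than $16n^2$ mixed steps in each direction $k$.
\end{claim}

\noindent\textit{Proof of Claim \ref{upper}.}
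Let $\{x,x+u_k\}$ be a mixed step. Exactly one of the edges $e_x$ and $e_{x+u_k}$ differs in colour from $f^k_x$. Divide the mixed steps in direction $k$ into four classes, according to the colour of $f^k_x$ and to which of the two edges this is.

Suppose that one class consists of the steps starting at $x^1,\ldots,x^r$, numbered so that $s_k(x^1)<\cdots<s_k(x^r)$. Let $Y'$ be the set of edges $f^k_{x^j}$. Let $Y$ be the set of edges of the opposite colour singled out by the class. Thus either $Y=\{e_{x^1},\ldots,e_{x^r}\}$ or $Y=\{e_{x^1+u_k},\ldots,e_{x^r+u_k}\}$.

Let $S$ be the $r\times r$ matrix with $S_{ij}=1$ for $i\leq j$ and $S_{ij}=-1$ for $i>j$. In the first case $M_k[Y,Y']=S$. In the second case, Lemma \ref{order} shows that $s_k(x^i+u_k)\leq s_k(x^j)$ exactly when $i<j$, so $M_k[Y,Y']=-S^T$.

The matrix $S$ is invertible. Indeed, for $i<r$ the difference between rows $i$ and $i+1$ is twice the $i$-th unit vector, and the last row has a non-zero last entry. So $M_k[Y,Y']$ has rank $r$ in both cases.

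One of $Y,Y'$ is entirely red and the other is entirely blue. Each of $H_0$ and $H_k$ has $2n^2$ vertices, so Proposition \ref{rank} gives $r\leq4n^2-2$. Adding up the four classes proves the claim.

\hfill\textit{End of proof of Claim \ref{upper}.}

\begin{claim}
\label{lower}
There are at least $4\mu(1-\mu)n^3$ mixed steps in total.
\end{claim}

\noindent\textit{Proof of Claim \ref{lower}.}
This is the usual isoperimetric estimate for a grid, which we prove by the method of canonical paths \cite{JS}. For each ordered pair $(x,y)$ of points of $X$, walk from $x$ to $y$ by changing the first coordinate monotonically, then the second, the third and the fourth.

Consider a step in direction $k$, between the values $j-1$ and $j$ of that coordinate. If the walk from $x$ to $y$ uses this step, then $y_l$ is determined for $l<k$ and $x_l$ is determined for $l>k$. Moreover one of $x_k,y_k$ is less than $j$ and the other is not. So the step is used by at most $2j(n-j)n^3\leq n^5/2$ walks.

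There are $2\mu(1-\mu)n^8$ ordered pairs of points with different colours, and the walk of each such pair uses a mixed step. Dividing by $n^5/2$ proves the claim.

\hfill\textit{End of proof of Claim \ref{lower}.}

\medskip
The two claims give $4\mu(1-\mu)n^3<64n^2$, as required.
\end{proof}

\subsection{Proof of Main Theorem.}

\begin{thm}[Main Theorem]
\label{Main}
Let $\mathcal F$ be a complete fan in $\R^d$, where $d\geq4$. Then $\mathcal F$ has a flag unimodular refinement $\Sigma$ which is not constructible, and so not shellable. Given a maximal cone $\sigma$ of $\mathcal F$, we can also arrange that the subfan of $\Sigma$ subdividing $\sigma$ is not constructible.
\end{thm}

\begin{proof}
By Lemma \ref{reduction} and Proposition \ref{facts}(i), it is enough to show that $\mathcal G_n$ is obstructing for $n=72$.

Suppose that $\mathcal G_{72}$ is a subfan of a complete simplicial fan in $\R^4$, and that a constructible $3$-dimensional subcomplex of the corresponding sphere contains $G$. Apply Lemma \ref{balanced} to the edges of $H_0$. We obtain a ball containing a proportion $\mu$ of them, with $\frac13<\mu\leq\frac23$. Then
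\[
\mu(1-\mu)\geq\frac29=\frac{16}{72},
\]
which contradicts Proposition \ref{uneven}.
\end{proof}

\begin{rmk}
The graph $G$ used here has $10\cdot72^2=51840$ vertices. We have not tried to make it small, nor estimated the number of rays of the final fan. For larger $n$ the failure of shellability becomes more severe. One step of a shelling adds at most six edges, so Proposition \ref{uneven} shows that every partial shelling contains only a proportion $O(1/n)$ of the edges of $H_0$.
\end{rmk}

\begin{cor}
\label{tetrahedron}
For every $m\geq3$ the $m$-simplex has a linear triangulation which is not constructible.
\end{cor}

\begin{proof}
Apply Theorem \ref{Main} to the fan of coordinate orthants in $\R^{m+1}$, taking $\sigma$ to be the non-negative orthant. Intersect the resulting subdivision of $\sigma$ with the hyperplane on which the coordinates sum to $1$.
\end{proof}

A \dfn{torus-invariant affine paving} of a complex toric variety $V$ is a chain $\emptyset=U_0\subset U_1\subset\cdots\subset U_r=V$ of torus-invariant open subsets such that each $U_i\setminus U_{i-1}$ is isomorphic to an affine space. Smooth projective toric varieties have such pavings, and this is the classical way of computing their homology \cite[Section 5.2]{Ful}. Jurkiewicz \cite{Jur} showed that, in the non-projective case, the cells defined by a particular one-parameter subgroup may fail to form a paving. We can now rule out all invariant pavings at once.

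\begin{cor}
\label{toric}
For every $d\geq4$ there is a smooth complete toric variety of dimension $d$ with no torus-invariant affine paving.
\end{cor}

\begin{proof}
Let $\Sigma$ be as in Theorem \ref{Main}. Its toric variety $V$ is smooth and complete. Suppose that $U_0\subset\cdots\subset U_r$ is a torus-invariant affine paving of $V$. By the orbit--cone correspondence \cite[Section 3.2]{CLS}, each $U_i$ with $i\geq1$ is the toric variety of a subfan $\Sigma_i$. Put $\Sigma_0=\emptyset$.

The stratum $U_i\setminus U_{i-1}$ is an irreducible union of orbits. So it is an invariant open subset of the orbit closure associated with some cone $\tau_i$. As it is an affine toric variety, there is a cone $\sigma_i\supseteq\tau_i$ with
\[
\Sigma_i\setminus\Sigma_{i-1}=\{\rho\in\Sigma:\tau_i\subseteq\rho\subseteq\sigma_i\}.
\]
The stratum is then the product of an affine space with $(\C^*)^{d-\dim\sigma_i}$, which forces $\dim\sigma_i=d$.

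It follows that $\Sigma_i$ consists of the faces of $\sigma_1,\ldots,\sigma_i$. The faces of $\sigma_i$ which lie in $\Sigma_{i-1}$ are exactly those not containing $\tau_i$. For $i\geq2$ we have $\tau_i\neq\{0\}$, so these faces form a non-empty union of facets of $\sigma_i$. Hence $\sigma_1,\ldots,\sigma_r$ is a shelling of $\Sigma$, contradicting Theorem \ref{Main}.
\end{proof}

\end{document}
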